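\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem*{nc}{Notation and Convention}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Mor}{\operatorname{Mor}}

\begin{document}

\title[Severi's dimension problem for surfaces]
{Severi's dimension problem for rational surfaces of large degree in $\PP^3$}
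\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all large $d$, we prove that the rational surfaces of degree $d$ in
$\PP^3$ depend on exactly $d^2+2d+3$ parameters, and we count those passing
through this number of general points. The same answers hold for the
surfaces which are not of general type. No assumption is made on the
singularities.
\end{abstract}
\maketitle

\section{Introduction and Main result}

How many parameters does a rational surface of degree $d$ in $\PP^3$ have?
We answer this question for large $d$. It is the two-dimensional case of a
classical problem on plane curves, which we recall first. The ground field
is $\CC$.

\subsection{Severi's problem}

The following theorem goes back to Severi. Modern proofs were given by
Zariski (\cite{Z}) and by Arbarello and Cornalba (\cite{AC}).

\begin{thm}
For $0\leq g\leq\binom{d-1}{2}$, the integral plane curves of degree $d$ and
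geometric genus $g$ form a family of dimension $3d+g-1$.
\end{thm}

Harris (\cite{Harris}) proved that this family is irreducible. For $g=0$,
the number of its members through $3d-1$ general points is given by
Kontsevich's recursion (\cite{KM}).

\subsection{Two-dimensional analogue of Severi's problem}

Let $\Sigma_d:=|\cO_{\PP^3}(d)|$. Let $\cR_d\subset\Sigma_d$ be the set of
integral rational surfaces, and let $\cN_d\supset\cR_d$ be the set of integral
surfaces whose desingularization is not of general type. Both sets are
constructible.

\begin{prob}\label{prob}
Determine the dimensions of $\cR_d$ and $\cN_d$ and their largest
components. Count the members passing through the maximal number of general
points.
\end{prob}

The method used for curves gives an upper bound. Let $S$ be a
desingularization of a general member of a family, and let $H$ be the
pull-back of a plane. The tangent space of the family injects into the space
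of sections of the normal sheaf of $S\to\PP^3$ modulo torsion
(cf.\ \cite{Ho}), hence into $H^0(S,K_S+4H)$. The last space has dimension
\[
\chi(\cO_S)+2K_S\cdot H+8d\leq \chi(\cO_S)+2d^2 .
\]
A lower bound comes from \emph{monoids}, that is, integral surfaces with a
point of multiplicity $d-1$ (see \cite{JLP}). In suitable coordinates a
monoid has an equation
\begin{equation}\label{eq-monoid}
x_0F_{d-1}(x_1,x_2,x_3)+F_d(x_1,x_2,x_3)=0,
\end{equation}
so it is rational. For $d\geq3$ these two observations give
\begin{equation}\label{eq-classical}
d^2+2d+3\leq\dim\cR_d\leq 2d^2+1 .
\end{equation}
We know of no better bound for large $d$ in the literature. For plane
curves, the bound from the normal sheaf is attained, and the monoids, with
their $2d+2$ parameters, form a small subfamily.

Particular classes of rational surfaces have been enumerated. Coray and
Vainsencher (\cite{CV}) counted ruled cubics, and Coskun (\cite{Co1},
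\cite{Co2}) counted scrolls and del Pezzo surfaces. Landesman and Patel
(\cite{LP}) studied del Pezzo surfaces through general points. When the
birational type is unrestricted, the dimensions of Chow varieties were
studied by Eisenbud and Harris (\cite{EH}) and by Lehmann (\cite{Le}). For
the birational invariants of curves through many general points of a
variety, see Chen, Lazarsfeld and Moretti (\cite{CLM}).

\subsection{Main result}

The \emph{canonical volume} $v(X)$ of an integral projective surface $X$ is
the number $K^2$ of its minimal model if $X$ is of general type, and $0$
otherwise. It is constant on a dense open subset of any irreducible family.

\begin{thm}\label{thm-main}
There is an absolute constant $c$ with the following property. Let
$\cF\subset\Sigma_d$ be an irreducible locally closed subset whose general
member is integral, has canonical volume $v$, and is not a monoid. Then
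\[
\dim\cF\leq\frac{d^2}{2}+c\,\bigl(d^{9/5}+v\bigr).
\]
\end{thm}

The coefficient $1/2$ is optimal, already for rational surfaces. The theorem
solves Problem \ref{prob} for large $d$: it is the lower bound in
(\ref{eq-classical}) that is attained.

\begin{cor}\label{cor-main}
There is an integer $d_0$ such that the following hold for all $d\geq d_0$.
\begin{enumerate}
\item We have $\dim\cR_d=\dim\cN_d=d^2+2d+3$. Each of the two sets has
exactly one component of this dimension, and its general member is a monoid.
\item Exactly
\[
8\binom{R}{3},\qquad\text{where } R=\binom{d+1}{3},
\]
members of $\cN_d$ pass through $d^2+2d+3$ general points of $\PP^3$. All of
them are monoids, hence rational. No member of $\cN_d$ passes through
$d^2+2d+4$ general points.
\end{enumerate}
\end{cor}

The constants $c$ and $d_0$ are effective, but we do not compute them.
Problem \ref{prob} is not settled here for $d<d_0$.

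\subsection{Outline of Proof of Theorem \ref{thm-main}}

The term $d^2/2$ accounts for one plane section of a surface $X$. We try to
reconstruct $X$ from the normalization $C$ of this section, using few
further parameters.

On a desingularization of $X$ we contract the $(-1)$-curves of small degree.
This is the adjunction process of Castelnuovo and Enriques, which Schicho
(\cite{Sc}) used to bound degrees of parametrizations. It leads to a surface
$T$ with few moduli. By the bend-and-break theorem of Miyaoka and Mori
(\cite{MM}), the map $C\to T$ has few deformations. The points that have to be
blown up again are of two kinds. Singular points of the image of $C$ require
no parameter, and smooth points require one each. So the inequality follows
unless there are many points of the second kind.

In that case $C$ lies on a surface where its self-intersection is much larger
than $d$. Pencils of small degree on such a curve extend to the surface
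(Serrano \cite{Se}). We use the vector bundle approach to this fact due to
Reider and Lazarsfeld (\cite{R}, \cite{La}). It attaches to a general point
of $X$ a line through that point, and these lines form a surface of small
degree in the Grassmannian. A second parameter count shows that the
inequality can fail only if the lines pass through a common point and $X$ is
a monoid.

\subsection{Organization of the paper}

Section \ref{sec-prelim} contains the tools for counting parameters. In
Section \ref{sec-setting} we state Theorem \ref{thm-core}, a version of the
main theorem for a single surface, and Proposition \ref{prop-half}. The
proposition is proved in Section \ref{sec-half}. Section \ref{sec-lines}
treats congruences of lines, and Section \ref{sec-core} completes the proof
of Theorem \ref{thm-core}. We deduce Theorem \ref{thm-main} and Corollary
\ref{cor-main} in Section \ref{sec-main}. Section \ref{sec-remarks} discusses
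sharpness.

\begin{nc}
\leavevmode
\begin{itemize}
\item All constants implied by $O(\cdot)$ are absolute.
\item We write $g(B)$ for the genus of a smooth projective curve $B$, and
$q(S)=h^1(S,\cO_S)$ for a smooth projective surface $S$.
\item A \emph{pencil} on $S$ is a dominant rational map to a smooth projective
curve, of any genus, whose general fiber is irreducible. For a divisor $M$,
the \emph{$M$-degree} of the pencil is $M\cdot F$, where $F$ is the closure of
a general fiber.
\item $\GG\subset\PP^5$ is the Grassmannian of lines in $\PP^3$.
\item We use the classification of surfaces (\cite{BHPV}) freely.
\end{itemize}
\end{nc}

\section{Preliminaries}\label{sec-prelim}

\subsection{Fields of definition}

We count parameters by transcendence degrees. During a count we keep an
algebraically closed subfield $k\subset\CC$ of finite transcendence degree,
initially $\overline{\QQ}$, together with $k$-structures on the objects
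already treated. A further object has \emph{cost at most $n$} if it acquires
a compatible structure after $k$ is replaced by an algebraically closed
extension in $\CC$ of relative transcendence degree at most $n$.

A complex point $x$ of a scheme $Y$ locally of finite type over $k$ has cost
at most $\dim_xY_{\CC}$. Thus, on a smooth projective surface $S$ defined over
$k$, a point costs at most $2$ and a line bundle costs at most $q(S)$. A
section of a vector bundle $\cE$ defined over $k$ costs at most $h^0(\cE)$.
A complex point of $Y$ which is not $k$-rational has uncountably many
conjugates under $\mathrm{Aut}(\CC/k)$. Applying this to a Hilbert scheme, we
see that a closed subscheme of a projective $k$-variety with countably many
conjugates is defined over $k$.

\begin{lem}\label{lem-cost}
Let $C$ be a smooth projective curve defined over $k$.
\begin{enumerate}
\item A rational function of degree at most $a$ on $C$ costs at most $2a+1$.
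\item A covering $C'\to C$ with at most $n$ branch points costs at most $n$.
\item A morphism $\varphi:C\to B$ of degree $a$ onto a smooth projective
curve, together with $B$, costs at most $2a+1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The function is determined by its zeros, its poles and a scalar.

(2) In characteristic zero, the \'etale fundamental group of a curve is
unchanged by an extension of algebraically closed fields.

(3) If $B=\PP^1$, use (1). Otherwise recall that $\CC(C)$ has only countably
many subfields of positive genus containing $\CC$ (de Franchis and Severi;
see \cite{Ka}). Hence the divisor $C\times_BC\subset C\times C$ is defined
over $k$. So is the map $C\to\mathrm{Sym}^aC$, $p\mapsto\varphi^*\varphi(p)$,
and $B$ is the normalization of its image.
\end{proof}

\subsection{Curves on surfaces}

\begin{lem}\label{lem-CS}
Let $C$ be a smooth projective curve which maps birationally onto a curve of
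degree $e$ in a projective space. Let $\varphi:C\to B$ be a morphism of
degree $a$ onto a smooth projective curve. Then
\[
g(C)\leq a\,g(B)+(a-1)(e-1),
\]
and $\varphi$ has at most $2(a-1)e$ branch points.
\end{lem}

\begin{proof}
A general linear combination of affine coordinates is a function of degree at
most $e$ which generates $\CC(C)$ over $\CC(B)$. The first assertion is
therefore the Castelnuovo--Severi inequality (\cite[Theorem 3.11.3]{St}). The
second follows by the Hurwitz formula.
\end{proof}

We use bend-and-break in the following form (\cite{MM},
\cite[Proposition 3.5]{D}). Let $\gamma:C\to T$ be a non-constant morphism
from a smooth projective curve to a projective variety, let $L$ be an ample
$\QQ$-divisor on $T$, and let $\Delta\subset C$ be a non-empty finite set. If
the scheme of morphisms agreeing with $\gamma$ on $\Delta$ has positive
dimension at $[\gamma]$, then some rational curve $\Gamma\subset T$ meets
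$\gamma(\Delta)$ and satisfies
$L\cdot\Gamma\leq 2\,(L\cdot\gamma_*C)/|\Delta|$.

\begin{prop}\label{prop-mor}
Let $C$ be a smooth projective curve with $g(C)\geq2$, and let
$\gamma:C\to T$ be a morphism to a smooth projective surface which is
birational onto its image. Assume that $M:=\gamma_*C$ is nef and big, and
that every pencil on $T$ has $M$-degree at least $a>0$. Then
\[
\dim_{[\gamma]}\Mor(C,T)\leq 2+\frac{8M^2}{a}.
\]
\end{prop}

\begin{proof}
Let $n$ be the dimension in question. We may assume $n\geq3$. Put
$b:=\lfloor(n-1)/2\rfloor$. Add a small ample $\QQ$-divisor to $M$ to obtain an
ample $L$ with $L\cdot M\leq2M^2$. Fixing the values at $b$ points lowers the
dimension by at most $2b$. Hence for every set $\Delta$ of $b$ points, some
rational curve of $L$-degree at most $4M^2/b$ meets $\gamma(\Delta)$. Since
$\gamma(C)$ is not rational, each rational curve meets it in finitely many
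points. Varying $\Delta$, we obtain infinitely many rational curves of
$L$-degree at most $4M^2/b$.

These curves lie in finitely many algebraic equivalence classes. If $q(T)=0$,
two of them are linearly equivalent. The Stein factorization of the resulting
map to $\PP^1$ is a pencil of $M$-degree at most $4M^2/b$. If $q(T)>0$, the
Albanese map contracts all of them, so its image is a curve. Its Stein
factorization is a pencil, and one of our curves is a smooth fiber. So this
pencil also has $M$-degree at most $4M^2/b$.

In both cases $b\leq4M^2/a$, and we have $n\leq2b+2$.
\end{proof}

\subsection{Adjunction}

\begin{prop}\label{prop-adj}
Let $S$ be a smooth projective surface with canonical volume $v$. Let $M$ be
a smooth irreducible curve of genus $\pi$ on $S$ with $e:=M^2>0$. Let $t>0$ be
a real number such that every pencil on $S$ has $M$-degree at least $3t$.
Successively contract $(-1)$-curves on which the push-forward of $M$ has
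degree less than $t$, in any order, until none is left. Denote the result by
$\rho:S\to T$, and put $M_T:=\rho_*M$. Then:
\begin{enumerate}
\item $M_T^2\leq 2e+4t\pi+t^2(9+v)$;
\item if $t>1$, then $\pi\geq2$;
\item the surface $T$ has cost $O(1+v+\pi/t+e/t^2)$.
\end{enumerate}
\end{prop}

\begin{proof}
The divisor $M_T$ is nef and big. For an irreducible curve $F\subset T$ with
strict transform $\widetilde F$ we have
\begin{equation}\label{eq-pencil}
M\cdot\widetilde F\leq M\cdot\rho^*F=M_T\cdot F .
\end{equation}
We claim that $tK_T+M_T$ is nef. Otherwise, by the cone theorem, it is
negative on a $K_T$-negative extremal ray. By construction this ray is not
spanned by a $(-1)$-curve. So either $T$ is ruled with fibers of $M_T$-degree
less than $2t$, or $T=\PP^2$ and a line has $M_T$-degree less than $3t$. By
(\ref{eq-pencil}), both contradict the assumption on pencils.

Let $m_i\in[0,t)$ be the degrees of the contracted curves. Then
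\[
M_T^2=e+\sum m_i^2,\qquad K_T\cdot M_T=K_S\cdot M-\sum m_i,\qquad
K_S\cdot M=2\pi-2-e .
\]
From $(tK_T+M_T)^2\geq0$ we obtain
\begin{equation}\label{eq-square}
0\leq\sum m_i^2\leq\sum m_i(2t-m_i)\leq t^2K_T^2+4t\pi+e .
\end{equation}
Since $K_T^2\leq9+v$, this proves (1). From $(tK_T+M_T)\cdot M_T\geq0$ we obtain
$tK_S\cdot M+e\geq0$. Hence $2\pi-2\geq e(1-1/t)$, which proves (2).

We prove (3). Let $T\to T_0$ be a birational morphism to a minimal surface.
By (\ref{eq-square}), it consists of
\[
K_{T_0}^2-K_T^2\leq 9+v+4\pi/t+e/t^2
\]
blowing-ups, each of cost at most $2$. It remains to show that $T_0$ has cost
$O(1+v+\pi/t)$. If $T_0$ is rational, it has cost $0$. If it has Kodaira
dimension zero, it has cost at most $19$. Three cases are left.

\smallskip
\noindent\textbf{Case 1}. $T_0$ is ruled over a curve $B$ of genus $g\geq1$.

The map $M\to B$ has degree at least $3t$, so $g\leq1+\pi/(3t)$. The surface
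$T_0$ is the projectivization of an extension of a line bundle $\cL$ by
$\cO_B$ with $\deg\cL\leq2g$ (\cite[V, \S2]{Hart}). The curve, the line bundle
and the extension class cost at most $3g$, $g$ and $h^1(\cL^{-1})\leq4g$
respectively.

\smallskip
\noindent\textbf{Case 2}. $T_0$ has Kodaira dimension one.

Let $T_0\to B$ be the elliptic fibration. Put $g:=g(B)$ and
$\chi:=\chi(\cO_{T_0})\geq0$, and let $s$ be the number of multiple fibers. By
the canonical bundle formula, $K_{T_0}$ is numerically a positive multiple of
a fiber, with coefficient at least $2g-2+\chi+s/2$. Therefore
\[
3t\,(2g-2+\chi+s/2)\leq K_S\cdot M\leq2\pi ,
\]
and $g,\chi,s$ are all $O(1+\pi/t)$.

The Jacobian fibration is given by a line bundle $\cL$ of degree $\chi$ on $B$
and by sections of $\cL^4$ and $\cL^6$. The curve $B$ costs at most $3g$. The
zeros of the discriminant cost at most $12\chi$, and they determine $\cL$ up to
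$12$-torsion. The two sections cost at most $10\chi+2$, and the positions of
the multiple fibers cost at most $s$. Let $B^\circ$ be the complement of all
these points, and let $J\to B^\circ$ be the Jacobian elliptic scheme. Both are
now defined over $k$.

Over $B^\circ$, the surface $T_0$ is a $J$-torsor. It has a multisection, so its
class is torsion and comes from $H^1_{\text{\'et}}(B^\circ,J[n])$ for some $n$.
This group is the same over $k$ and over $\CC$. Hence the torsor is defined
over $k$, and so is its minimal model $T_0$.

\smallskip
\noindent\textbf{Case 3}. $T_0$ is of general type.

By Catanese (\cite{Ca}), the moduli space of surfaces of general type has
dimension at most $10\chi(\cO_{T_0})+3K_{T_0}^2+108$ at $T_0$. This is $O(v)$
by Noether's inequality.
\end{proof}

\section{Setting}\label{sec-setting}

Let $X\subset\PP^3$ be an integral surface of degree $d\geq3^5$ and canonical
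volume $v$. Let $\tau(X)$ be the transcendence degree over $\QQ$ of the field
generated by the ratios of the coefficients of an equation of $X$. Let
$f:S\to X$ be the minimal desingularization of the normalization of $X$, and
let $H$ be the pull-back of a plane. Then $H^2=d$, and every $(-1)$-curve on
$S$ has positive $H$-degree.

\begin{thm}\label{thm-core}
At least one of the following holds:
\begin{enumerate}
\item[(i)] $\tau(X)\leq d^2/2+O(d^{9/5}+v)$;
\item[(ii)] $X$ is a monoid.
\end{enumerate}
\end{thm}

The first step of the proof produces lines through the points of $X$. A
\emph{congruence through $X$} is a rational map $\lambda:S\dashrightarrow\GG$,
generically finite onto its image, such that the line $\lambda(s)$ contains
$f(s)$ for general $s\in S$. Its \emph{degree} is the product of the degree of
$\lambda$ and the degree of its image in $\PP^5$.

\begin{prop}\label{prop-half}
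At least one of the following holds:
\begin{enumerate}
\item[(i)] $\tau(X)\leq d^2/2+O(d^{9/5}+v)$;
\item[(ii)] there is a congruence through $X$ of degree at most $16\sqrt d$.
\end{enumerate}
\end{prop}

\section{Proof of Proposition \ref{prop-half}}\label{sec-half}

Planes defined over $\QQ$ are Zariski dense in the dual projective space. So
we can choose such planes $\Pi$ which are general with respect to $X$. Then
$f^*\Pi$ is a smooth irreducible curve, and it is the normalization of the
plane curve $X\cap\Pi$ of degree $d$.

\subsection{Pencils of small degree}

\begin{lem}\label{lem-small}
If $S$ has a pencil of $H$-degree $a$, then $\tau(X)\leq d^2/2+O(a^2d)$.
\end{lem}

\begin{proof}
Let $\varphi:S\dashrightarrow B$ be the pencil. Choose distinct planes
$\Pi_0,\dots,\Pi_a$ as above such that the curves $C_i:=f^*\Pi_i$ avoid the base
points of $\varphi$. Let $\varphi_i:C_i\to B$ and $f_i:C_i\to\Pi_i$ be the
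restrictions of $\varphi$ and $f$. Each $\varphi_i$ has degree $a$.

The pair $(C_0,f_0)$ costs at most $d(d+3)/2$. By Lemma \ref{lem-cost},
$(B,\varphi_0)$ then costs at most $2a+1$. For $1\leq i\leq a$, the covering
$(C_i,\varphi_i)$ costs at most $2(a-1)d$ by Lemmas \ref{lem-cost} and
\ref{lem-CS}. The map $f_i$ is given by two rational functions of degree at
most $d$, so it costs at most $4d+2$. The total cost is $d^2/2+O(a^2d)$.

We show that $X$ is defined over the resulting field $k$. Let
$\sigma\in\mathrm{Aut}(\CC/k)$. The conjugate surface $S^\sigma$ has a pencil
$\varphi^\sigma$ over the same curve $B$, and it contains the curves $C_i$ with
the same maps $\varphi_i$ and $f_i$. For general $b\in B$, the images in $\PP^3$
of the fibers of $\varphi$ and $\varphi^\sigma$ over $b$ are irreducible curves
of degree $a$. Both contain the set
\[
\bigcup_{i=0}^{a}f_i\bigl(\varphi_i^{-1}(b)\bigr),
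\]
which consists of $a(a+1)$ distinct points. Two distinct irreducible curves of
degree $a$ have at most $a^2$ common points, so the two images coincide. As
$b$ varies they sweep out $X$ and $X^\sigma$. Hence $X^\sigma=X$.
\end{proof}

\subsection{Preparation}

Put $t:=d^{1/5}\geq3$. If $S$ has a pencil of $H$-degree at most $t^2$, then (i)
holds by Lemma \ref{lem-small}. So for the rest of this section we assume:
\begin{equation}\label{eq-nopencil}
\text{every pencil on $S$ has $H$-degree greater than $t^2$.}
\end{equation}

Choose general coordinates $x_0,\dots,x_3$ over $\QQ$. Let $\Pi$ be the plane
$x_0=0$, and put $C:=f^*\Pi$. Then $\pi:=g(C)\leq d^2/2$. Neither of the pairs
$(x_1,x_3)$ and $(x_2,x_3)$ has a common zero on $C$.

Since $t^2\geq3t$, Proposition \ref{prop-adj} applies with $M=C$. We perform
the contractions in two stages,
\[
S\xrightarrow{\ \mu\ }S_1\longrightarrow T .
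\]
In the first stage we contract $(-1)$-curves of degree at most $1$ as long as
possible. Let $\ell$ be the number of these contractions.

If a $(-1)$-curve of degree $m$ appears at some step, then its total transform
on any earlier surface has degree $m$ and contains a $(-1)$-curve. By nefness,
the latter has degree at most $m$. It follows that all curves contracted in
the first stage have degree exactly $1$, and that all curves contracted in the
second stage have degree at least $2$. The degree of a contracted curve is
the multiplicity of the image of $C$ at the resulting point. Therefore:
\begin{enumerate}
\item[(a)] $S_1\to T$ is a sequence of blowing-ups at singular points of the
images of $C$;
\item[(b)] $\mu$ maps $C$ isomorphically onto a curve $C_1\subset S_1$ with
$C_1^2=d+\ell$, and $\mu$ is a sequence of $\ell$ blowing-ups at points of the
strict transforms of $C_1$.
\end{enumerate}

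\subsection{Proof of the case (i) in Proposition \ref{prop-half}}

We show that (i) holds if $\ell\leq d^{3/2}$.

The curve $C$ with its map to $\Pi$ costs at most $d(d+3)/2$. By Proposition
\ref{prop-adj} (3), the surface $T$ costs $O(v+d^2/t)$.

Let $\gamma:C\to T$ be the natural map, and put $M_T:=\gamma_*C$. We have
$\pi\geq2$ by Proposition \ref{prop-adj} (2). By (\ref{eq-pencil}) and
(\ref{eq-nopencil}), every pencil on $T$ has $M_T$-degree greater than $t^2$.
So Propositions \ref{prop-mor} and \ref{prop-adj} (1) show that $\gamma$ costs
at most
\[
2+\frac{8}{t^2}\bigl(2d+4t\pi+t^2(9+v)\bigr)=O(v+d^2/t).
\]

An integral curve defined over $k$ has only $k$-rational singular points.
Hence, by (a), the surface $S_1$ and the embedding of $C$ in it have cost $0$.
By (b), the surface $S$ and the embedding $C\subset S$ then cost at most $\ell$.

Finally we treat $f$. Identify $\cO_S(H)$ with $\cO_S(C)$ so that $x_0$ becomes
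the canonical section. The map $C\to\Pi$ is defined over $k$. So there is
$c_0\in\CC^\times$ such that the three sections $c_0^{-1}x_i|_C$, $1\leq i\leq3$,
are defined over $k$. They lift to $H^0(S,\cO_S(C))$ over $\CC$, hence they
have lifts $y_i$ defined over $k$. The kernel of the restriction to $C$ is
spanned by $x_0$, so $x_i=c_0y_i+c_ix_0$ with $c_i\in\CC$. Thus $f$ costs at
most $4$.

Adding up, we obtain
\[
\tau(X)\leq\frac{d(d+3)}{2}+O(v+d^{9/5})+\ell+4 ,
\]
and (i) follows.

\subsection{Proof of the case (ii) in Proposition \ref{prop-half}}

We show that (ii) holds if $\ell>d^{3/2}$. In this case
$D:=C_1^2>d^{3/2}>4d$.

Regard $\cO_C(H)$ as a line bundle of degree $d$ on $C_1$. For $j=1,2$, define
a vector bundle $\cV_j$ of rank two on $S_1$ by the exact sequence
\[
0\to\cV_j\to\cO_{S_1}^{\oplus2}\xrightarrow{(x_j,\,x_3)}\cO_C(H)\to0 .
\]
It has $c_1=-C_1$ and $c_2=d$, so $c_1^2>4c_2$. By Bogomolov's instability
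theorem (\cite{B}; see also \cite{La}), there are a divisor $A_j$, a finite
subscheme $\xi_j$ and an exact sequence
\[
0\to\cO(-A_j)\to\cV_j\to\cI_{\xi_j}(A_j-C_1)\to0
\]
such that $(C_1-2A_j)^2\geq D-4d>0$ and $C_1-2A_j$ has positive intersection
with every ample divisor. The Hodge index theorem gives
\[
(C_1-2A_j)\cdot C_1\geq\sqrt{D(D-4d)}\geq D-4d ,
\]
that is,
\begin{equation}\label{eq-AC}
A_j\cdot C_1\leq2d .
\end{equation}

The inclusion $\cO(-A_j)\subset\cO_{S_1}^{\oplus2}$ is given by sections
$\alpha_j,\alpha_j'\in H^0(S_1,A_j)$, not both zero, such that
$\alpha_jx_j+\alpha_j'x_3$ vanishes on $C$. We have $\alpha_j\neq0$. Indeed,
otherwise $\alpha_j'$ vanishes on $C_1$, so $A_j-C_1$ is effective and
$C_1-2A_j$ has negative intersection with an ample divisor.

On $S$, the curve $C$ is the divisor of $x_0$. Dividing by $x_0$, we find
$\beta_j\in H^0(S,\mu^*A_j)=H^0(S_1,A_j)$ with
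\begin{equation}\label{eq-line}
\beta_1x_0+\alpha_1x_1+\alpha_1'x_3=0,\qquad
\beta_2x_0+\alpha_2x_2+\alpha_2'x_3=0
\end{equation}
on $S$. Evaluate the coefficients at a general point $s\in S$. Since
$\alpha_1\alpha_2\neq0$, the two equations then define a line $\lambda(s)$, and
this line contains $f(s)$.

The rational map $\lambda$ is not constant, because $X$ is not contained in a
line. If its image were a curve, its Stein factorization would be a pencil
whose general fiber is mapped by $f$ birationally onto a line. This
contradicts (\ref{eq-nopencil}). Hence $\lambda$ is a congruence through $X$.

The Pl\"ucker coordinates of $\lambda$ are, up to sign, the $2\times2$ minors of
(\ref{eq-line}). They are sections of $\cO_{S_1}(A_1+A_2)$. Let $N$ be the
moving part of the linear system which they span. Since $C_1$ is nef,
(\ref{eq-AC}) gives $0\leq N\cdot C_1\leq4d$. By the Hodge index theorem, the
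degree of the congruence is at most
\[
N^2\leq\frac{(N\cdot C_1)^2}{C_1^2}\leq\frac{16d^2}{d^{3/2}}=16\sqrt d .
\]
This completes the proof of Proposition \ref{prop-half}. \qed

\section{Sections of a congruence of lines}\label{sec-lines}

A congruence through $X$ exhibits $X$ as the image of a rational section of a
$\PP^1$-bundle. We count the parameters of the bundle and of the section
separately.

\begin{prop}\label{prop-cong}
Suppose that there is a congruence $\lambda$ through $X$ of degree $\kappa$.
\begin{enumerate}
\item If $\kappa=1$, then $X$ is a monoid.
\item We have $\tau(X)\leq d^2/\kappa+O\bigl(\kappa(d+\kappa)+v\bigr)$.
\end{enumerate}
\end{prop}

\subsection{Congruences of degree one}

Suppose $\kappa=1$. Then $\lambda$ is birational onto a plane contained in $\GG$.
Such a plane consists either of the lines in a fixed plane of $\PP^3$, or of
the lines through a fixed point $P$. The first case is impossible since $d>1$.
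In the second case $\lambda(s)$ is the line joining $P$ and $f(s)$. So the
projection of $X$ from $P$ is birational onto $\PP^2$, which means that $P$ has
multiplicity $d-1$ on $X$. This proves (1).

\subsection{Parameters of the congruence}

Let $S'\to S$ be a sequence of blowing-ups on which $\lambda$ becomes a morphism.
We keep the letter $H$ for the pull-back of $H$, and put
$A:=\lambda^*\cO_{\GG}(1)$. Then $A$ is base point free and $A^2=\kappa$.

A general member $\Gamma\in|A|$ is smooth and irreducible. It maps birationally
onto a curve of degree $H\cdot A$ in $\PP^3$, and two general sections of $A$
define a map $\Gamma\to\PP^1$ of degree $\kappa$.

Let $\cE'$ be the pull-back to $S'$ of the universal rank two quotient bundle
on $\GG$. Since $f(s)\in\lambda(s)$, there is an exact sequence
\begin{equation}\label{eq-E}
0\to\cO_{S'}(A-H)\to\cE'\to\cO_{S'}(H)\to0 .
\end{equation}
Thus $c_2(\cE')=H\cdot A-d$. The number $c_1(\cE')^2-c_2(\cE')$ is the degree of
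the pull-back of a Schubert class, so it is non-negative. Hence
\begin{equation}\label{eq-HA}
H\cdot A\leq d+\kappa .
\end{equation}
Lemma \ref{lem-CS} and the vanishing $H^1(S',\cO(-A))=0$ now give
\begin{equation}\label{eq-genus}
q(S')\leq g(\Gamma)\leq\kappa(d+\kappa).
\end{equation}

Every pencil on $S'$ has $A$-degree at least $1$. So we may apply Proposition
\ref{prop-adj} to $(S',\Gamma)$ with $t=1/3$. We obtain $\rho:S'\to T'$, where
$T'$ has cost $O(\kappa(d+\kappa)+v)$.

All the contracted curves have $A$-degree $0$. Therefore $\lambda$ descends to a
morphism $T'\to\GG$, and $\cE'$ descends to a bundle $\cE$ on $T'$. We regard $A$
and $\Gamma$ as lying on $T'$. The morphism $T'\to\GG$ is given by the line bundle
$A$ and six of its sections. Restriction to $\Gamma$ shows that
$h^0(A)\leq\kappa+2$. So this morphism, and with it $\cE$, costs at most
$q(S')+6(\kappa+2)$.

\subsection{Parameters of the section}

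Put $L:=\rho_*(H-A)$. The line bundle $\cO_{T'}(L)$ costs at most $q(S')$, and
$L\cdot A\leq d$ by (\ref{eq-HA}). The first arrow in (\ref{eq-E}) gives a
non-zero section of $\cE(L)$ outside finitely many points of $T'$, hence on all
of $T'$. This section determines the quotient in (\ref{eq-E}) at the generic
point. So it determines the rational map $T'\dashrightarrow\PP^3$ with image $X$.
Its cost is at most $h^0(T',\cE(L))$.

The bundle $\cE|_\Gamma$ is globally generated, so it is an extension of
$\cO_\Gamma(A)$ by $\cO_\Gamma$. Put $u:=d+\kappa+1$. Restricting to $\Gamma$
repeatedly, we obtain
\begin{align*}
h^0(T',\cE(L))
&\leq\sum_{i\geq0}h^0\bigl(\Gamma,\cE(L-iA)|_\Gamma\bigr)
\leq2\sum_{i\geq0}\max\{0,u-i\kappa\}\\
&\leq\frac{u^2}{\kappa}+2u=\frac{d^2}{\kappa}+O(d+\kappa).
\end{align*}
Adding the costs and using (\ref{eq-genus}), we obtain Proposition
\ref{prop-cong} (2). \qed

\section{Proof of Theorem \ref{thm-core}}\label{sec-core}

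By Proposition \ref{prop-half}, we may assume that there is a congruence through
$X$ of degree $\kappa\leq16\sqrt d$. If $\kappa=1$, then $X$ is a monoid by
Proposition \ref{prop-cong} (1). If $\kappa\geq2$, then Proposition
\ref{prop-cong} (2) gives
\[
\tau(X)\leq\frac{d^2}{2}+O(d^{3/2}+v),
\]
so (i) holds. \qed

\section{Proof of Theorem \ref{thm-main} and Corollary \ref{cor-main}}
\label{sec-main}

\subsection{Proof of Theorem \ref{thm-main}}

After enlarging $c$, we may assume $d\geq3^5$. Over a dense open subset of $\cF$
the surfaces have a simultaneous desingularization, and their plurigenera are
constant by \cite{I}. So, after shrinking $\cF$, every member is integral, has
canonical volume $v$, and is not a monoid.

Choose an algebraically closed field $k_0\subset\CC$ of finite transcendence
degree over which $\cF$ is defined. Let $X$ be a complex point of $\cF$ which is
generic over $k_0$. Then $\dim\cF\leq\tau(X)$, and Theorem \ref{thm-core} gives
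the result. \qed

\subsection{Proof of Corollary \ref{cor-main}}

(1) Let $Z\subset\PP^3\times\Sigma_d$ be the scheme of pairs $(P,X)$ such that $X$
has multiplicity at least $d-1$ at $P$. It is defined by the $R=\binom{d+1}{3}$
partial derivatives of order $d-2$, each of which is a section of $\cO(2,1)$.
For fixed $P$ these are independent linear conditions. Hence $Z$ is a projective
bundle over $\PP^3$, and
\[
\dim Z=\binom{d+3}{3}-1-R+3=d^2+2d+3=:n .
\]
If the curves $F_{d-1}=0$ and $F_d=0$ meet transversally, the surface
(\ref{eq-monoid}) is integral and has only one singular point. So $Z$ maps
birationally onto the closure $\cM_d\subset\Sigma_d$ of the set of monoids.
Thus $\cM_d$ is irreducible of dimension $n$.

Simultaneous desingularization and Noetherian induction show that the
plurigenera and the irregularity are constant on the strata of a finite
stratification of the locus of integral surfaces. This gives the
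constructibility of $\cR_d$ and $\cN_d$. By Theorem \ref{thm-main},
\[
\dim(\cN_d\setminus\cM_d)\leq d^2/2+c\,d^{9/5},
\]
which is less than $n$ for $d$ large. Since monoids are rational, (1) follows.

(2) For a constructible subset $W\subset\Sigma_d$, the set
\[
I_m(W):=\{(X,p_1,\dots,p_m)\in W\times(\PP^3)^m\mid p_1,\dots,p_m\in X\}
\]
has dimension $\dim W+2m$. So if $\dim W<m$, no member of $W$ contains $m$
general points. This proves the last assertion.

Let $\cM_d^\circ\subset\cM_d$ be a smooth dense open subset consisting of monoids.
By the same argument, every member of $\cN_d\cup\cM_d$ through $n$ general points
belongs to $\cM_d^\circ$. The variety $I_n(\cM_d^\circ)$ is integral of dimension
$3n$. By generic smoothness, its general fiber over $(\PP^3)^n$ is finite and
reduced. This fiber is the intersection of $\cM_d$ with $n$ hyperplanes, so it
has $\deg\cM_d$ points.

Let $h_1$ and $h_2$ be the hyperplane classes of $\PP^3$ and $\Sigma_d$. The class
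of $Z$ is $(2h_1+h_2)^R$. Hence $\deg\cM_d$ is the coefficient of
$h_1^3h_2^{R-3}$, which is $8\binom R3$. \qed

\section{Some Remarks}\label{sec-remarks}

\subsection{The coefficient $1/2$}

The next proposition shows that the leading term in Theorem \ref{thm-main} cannot
be lowered.

\begin{prop}
For $d\geq5$, there is an irreducible family of dimension $d^2/2+O(d)$ in $\cR_d$
whose general member is not a monoid.
\end{prop}

\begin{proof}
Write $d-1=e+e'$ with $|e-e'|\leq1$. Let $G_1$ and $G_2$ be general forms of
bidegrees $(e+1,e')$ and $(e,e'+1)$ in the two pairs of variables $(x_0,x_1)$ and
$(x_2,x_3)$. The surfaces $X=\{G_1+G_2=0\}$ move in a linear system of dimension
\[
(e+2)(e'+1)+(e+1)(e'+2)-1=d^2/2+O(d).
\]
The forms $G_1$ and $G_2$ are coprime and have consecutive degrees in $(x_0,x_1)$,
so $X$ is integral. A general line meeting the two lines $x_0=x_1=0$ and
$x_2=x_3=0$ meets $X$ in exactly one further point. Hence $X$ is birational to
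$\PP^1\times\PP^1$.

By Bertini's theorem, $X$ is smooth outside these two lines. Since $G_1$ is
general, it does not vanish identically in $(x_0,x_1)$ for any non-zero value of
$(x_2,x_3)$. So $X$ has multiplicity at most $e+1$ at each point of the first line.
Likewise it has multiplicity at most $e'+1$ on the second. Both numbers are less
than $d-1$.
\end{proof}

\subsection{The canonical volume}

The surfaces with a point of multiplicity $d-2$ form a family of dimension
$3d^2/2+O(d)$. A general member is birational to a double plane branched along a
smooth curve of degree $2d-2$, so it has $v=2(d-4)^2$ for $d\geq4$. The smooth
surfaces form a family of dimension $d^3/6+O(d^2)$ with $v=d(d-4)^2$. In both
examples the bound of Theorem \ref{thm-main} has the right order of magnitude,
and it would be false without the term $cv$.

\subsection{Small degrees}

Corollary \ref{cor-main} fails for $d=3$: smooth cubics are rational and have $19$
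parameters, whereas cubic monoids have $18$. We do not know whether it holds for
every $d\geq4$.

\end{document}
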